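\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cY{\mathcal{Y}}
\newcommand\EE{\mathbb{E}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\SL{\operatorname{SL}_2(\RR)}
\newcommand\SO{\operatorname{SO}(2)}
\newcommand\sys{\operatorname{sys}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Area{\operatorname{Area}}

\begin{document}

\title[Distance to the principal boundary]{Distance to the principal boundary for orbit closures of large genus}
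\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classical recurrence theorems show that a typical flat surface in an $\SL$-orbit closure has no very short saddle connection, with bounds that deteriorate at least exponentially in the genus. We prove a subexponential bound that holds for all orbit closures in all strata of abelian differentials. The main tool is an averaged form of the Hodge index inequality, applied to the screened potential of the zeros along a Teichm\"uller disk.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

A flat surface of area one leaves every compact subset of its stratum exactly when one of its saddle connections becomes short. Eskin--Masur--Zorich (\cite{EMZ}) classified the typical ways for this to happen, which make up the \emph{principal boundary}. Chen--Chen (\cite{CC}) located this boundary in the Deligne--Mumford compactification. Both descriptions concern saddle connections that are sufficiently short, and it is natural to ask at which scale this regime begins.

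Let $\sys(X)$ be the length of the shortest saddle connection on $X$, and let $\nu$ be an $\SL$-invariant probability measure on a stratum. The Siegel--Veech formula (\cite{Veech, EM}) bounds $\nu\{\sys\le\varepsilon\}$ by a constant times $\varepsilon^2$. For Masur--Veech measures the large genus behavior of such constants is known (\cite{Aggarwal, CMSZ}), and so is much of the local geometry of a typical surface (see e.g.\ \cite{BRV}). These results rest on volume asymptotics for strata.

For an arbitrary orbit closure one has the recurrence theory of Kerckhoff--Masur--Smillie, Eskin--Masur and Minsky--Weiss (\cite{KMS, EM, MW}). It adds short saddle connections to a complex one at a time and loses at least a constant factor at each step. The number of steps is linear in the genus. The explicit counting constants of Vorobets (\cite{Vorobets}) are doubly exponential, and the constants in the finer estimates of Dozier (\cite{Dozier}) depend on the orbit closure. To our knowledge, it was not known whether there are orbit closures on which every surface has a saddle connection that is exponentially short in the genus. We show that there are none.

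For a stratum $\cH(\mu)$ of genus $g\geq 2$ with $n$ zeros, put $N=2g-2+n$. Thus $2g-1\le N\le 4g-4$.

\subsection*{Main Result}
{\em There is an absolute constant $C$ such that every $\SL$-invariant probability measure $\nu$ on the area one locus of every stratum satisfies
$$\nu\big\{X:\ \sys(X)\le \exp(-N^{9/10})\big\}\ \le\ C\,N^{-1/200}.$$}

This is Theorem~\ref{thm:main}. It has consequences for each individual surface, stated in Corollary~\ref{cor:every}. For example, every $\SL$-orbit contains a surface with $\sys\ge\exp(-Cg^{9/10})$. If the number of zeros is bounded, the exponent $9/10$ improves to $1/2+o(1)$ (Theorem~\ref{thm:few}). We also prove an estimate in which the genus plays no role: for every $\nu$, the expected proportion of Delaunay triangles of aspect ratio at least $t$ is at most $600/t$ (Proposition~\ref{prop:thin}).

We expect that $\exp(-N^{9/10})$ can be replaced by a negative power of $N$, and that the Siegel--Veech constants of all orbit closures are bounded polynomially in the genus. We prove neither statement. In particular, the main result bounds the measure of the thin part but not the Siegel--Veech constant itself.

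Here is the idea of the proof. Most Delaunay triangles have a reasonable shape, so the size of the triangles changes gradually across the surface. A surface with a tiny saddle connection must then pass through many scales, with few triangles at most of them. There are two separate obstructions to this. First, the scale cannot vary much around a single zero of large cone angle, because of the unitarity inequality of Bargmann and Puk\'anszky (\cite{Bargmann, Pukanszky}) for the universal cover of $\SL$. Second, put an electric charge at each zero and screen the field at a given scale. If many zeros lie below that scale, a large flux crosses a small region. This makes the energy strongly superharmonic along the Teichm\"uller disk, which is impossible on average.

The method of computing a Laplacian along Teichm\"uller disks and averaging it over large circles is due to Kontsevich and Forni, for the Hodge norm (see \cite{Forni, FMZ}). Eskin--Kontsevich--Zorich (\cite{EKZ}) used it for the determinant of the flat Laplacian. We apply it to the resolvent. Our bound is modeled on the Hodge index theorem for the disjoint sections formed by the zeros over a Teichm\"uller curve. The screening is what makes it sensitive to a chosen scale.

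The paper is organized as follows. Section~\ref{sec:delaunay} controls the shapes of Delaunay triangles. Section~\ref{sec:one-zero} controls the scales around each zero and treats strata with few zeros. Section~\ref{sec:energy} studies the energy along a Teichm\"uller disk. Section~\ref{sec:main} combines these results.

\subsection*{Notation}
We write $\mu=(m_1,\dots,m_n)$, and $\cH_1(\mu)$ is the area one locus. The zero $\sigma_i$ has cone angle $2\pi\theta_i$, where $\theta_i=m_i+1$, so that $N=\sum\theta_i$. Throughout, $\nu$ is an $\SL$-invariant probability measure on $\cH_1(\mu)$, and $\EE$ is the expectation with respect to $\nu$. We pass to a level structure when needed, so that surfaces have no automorphisms. We set $g_t=\operatorname{diag}(e^t,e^{-t})$, denote by $r_\psi$ the rotation by $\psi$, and put
$$A=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad B=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
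The symbol $\|\cdot\|$ denotes an $L^2$ norm. The constants implicit in $\lesssim$ and $\gtrsim$ are \emph{absolute}.

\section{Shapes of Delaunay triangles}
\label{sec:delaunay}

\subsection{Delaunay triangulations}
\label{subsec:delaunay}

We refer to \cite[Section 4]{MS} for Delaunay triangulations and Voronoi cells. A Delaunay triangulation of $X$ has $2N$ triangles and $3N$ edges. The open circumdisk of each triangle is isometrically immersed in $X$ and misses the zeros. A shortest saddle connection at a given zero is always an edge. More generally, any collection of saddle connections with disjoint interiors has at most $3N$ elements.

Four given points of the plane become cocircular only under a null set of matrices in $\SL$. Hence the Delaunay triangulation is unique for $\nu$-almost every $X$.

For a Delaunay triangle $T$ with circumradius $R_T$ and shortest side of length $\ell_T$, define
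$$a(T)=\frac{2R_T}{\ell_T}\ge 1,\qquad J_T=[\log \ell_T,\ \log 2R_T],\qquad \cA(X)=\sum_T a(T).$$
We call $a(T)$ the \emph{aspect ratio}. The interval $J_T$ has length $\log a(T)$ and contains the logarithms of all three side lengths. The intervals of adjacent triangles therefore meet. Some triangle has area at least $1/2N$, so
\begin{equation}\label{eq:chain}
\textstyle\bigcup_T J_T\ \text{ is an interval containing $\log\sys(X)$ and a number $\ge-\log N$.}
\end{equation}

\subsection{Thin triangles are rare}

\begin{proposition}\label{prop:thin}
For all $t\ge1$ we have $\EE\,\#\{T: a(T)\ge t\}\le 1200\,N/t$.
\end{proposition}

\begin{proof}
We may assume that $t\ge 20$. Let $\cN(X)$ be the set of edges that have slope in $[-1,1]$ and are a shortest side of a triangle with $a(T)\ge t$. Since $\nu$ is invariant under $r_{\pi/2}$, the expectation in question is at most $4\,\EE\,\#\cN$.

Put $\lambda^2=t/10$ and $h=\operatorname{diag}(\lambda,\lambda^{-1})$. For integers $0\le j\le\lambda^2/5$, put $\psi_j=5j/\lambda^2$ and $Y_j=h^{-1}r_{-\psi_j}X$. Let $\cN_j$ be the set $\cN(Y_j)$, regarded as a set of saddle connections on $X$. Their directions on $X$ are within $\lambda^{-2}$ of $\psi_j$, so the sets $\cN_j$ are disjoint.

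We claim that no two saddle connections in $\bigcup_j\cN_j$ cross. This is clear within one $\cN_j$. Suppose that $\gamma\in\cN_j$ and $\gamma'\in\cN_{j'}$ cross at a point $p$, where $j\ne j'$ and $\gamma'$ is not longer than $\gamma$ on $X$. We work on $Y_j$. There $\gamma$ is a chord of length $\ell$ of an immersed disk without zeros, whose center is $o$ and whose radius is $R\ge t\ell/2$. The saddle connection $\gamma'$ has length at most $\lambda^2\ell\le R/5$, and its slope has absolute value at least $4$.

One of the two unit tangent vectors $e$ of $\gamma'$ thus makes an angle at most $\pi/3$ with the normal of $\gamma$ that points toward $o$. It follows that
$$(o-p)\cdot e\ \ge\ \tfrac12\sqrt{R^2-\ell^2/4}-\tfrac12\ell\ \ge\ R/3 .$$
Hence $p+xe$ lies in the open disk for $0\le x\le 2R/3$. Then an endpoint of $\gamma'$ lies in the open disk, which is a contradiction.

The claim gives $\sum_j\#\cN(Y_j)\le 3N$. There are at least $t/50$ terms, and each has expectation $\EE\,\#\cN$. So $\EE\,\#\cN\le150N/t$, which suffices.
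\end{proof}

Integrating this tail bound, we obtain for $M\ge2$
\begin{equation}\label{eq:moments}
\EE\sum_T\min\{a(T),M\}\lesssim N\log M,\qquad
\EE\sum_{a(T)>M}\Big(1+\log\frac{a(T)}M\Big)^2\lesssim \frac NM .
\end{equation}
In particular $\sum_T\log a(T)$ is in $L^2(\nu)$. Taking $M=\Lambda N$ and using Markov's inequality gives
\begin{equation}\label{eq:A-tail}
\nu\{\cA>\Lambda N\}\ \lesssim\ \frac{\log(\Lambda N)}{\Lambda}\qquad(\Lambda\ge1).
\end{equation}

\begin{remark}
Together with \eqref{eq:chain}, Proposition~\ref{prop:thin} already gives $\EE\log(1/\sys)\lesssim N$. This is the exponential bound that we want to improve.
\end{remark}

\section{Scales around a zero}
\label{sec:one-zero}

\subsection{The Voronoi radius}

Use polar coordinates $(r,\varphi)$ at $\sigma_i$, with $\varphi\in\RR/2\pi\theta_i\ZZ$. The Voronoi cell of $\sigma_i$ is $\{r<R_i(\varphi)\}$, where
\begin{equation}\label{eq:radius}
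R_i(\varphi)=\min_\gamma\frac{|\gamma|}{2\cos(\varphi-\varphi_\gamma)} .
\end{equation}
The minimum is over the saddle connections $\gamma$ leaving $\sigma_i$ in a direction $\varphi_\gamma$ with $|\varphi-\varphi_\gamma|<\pi/2$. Put $\rho_i=\log R_i$, and let the interval $I_i$ be the range of $\rho_i$. Its left endpoint is $\log(\ell_i/2)$, where $\ell_i$ is the length of a shortest saddle connection at $\sigma_i$.

Put $b_i(\varphi)=1/\cos(\varphi-\varphi_\gamma)$ for the minimizing $\gamma$, so that $|\rho_i'|\le b_i$. Each oriented Delaunay edge $\gamma$ is the minimizer on one arc. The ends of this arc correspond to the circumcenters of the two triangles adjacent to $\gamma$. On the arc we thus have $b_i\le a_\gamma$, where $a_\gamma$ is the larger of the two aspect ratios. Integrating powers of the secant over each arc gives
\begin{equation}\label{eq:b}
\begin{gathered}
\sum_i\int b_i^2\lesssim\cA(X),\qquad
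\sum_i\int_{b_i\le N} b_i^2\lesssim\sum_T\min\{a(T),N\},\\
\sum_i\int_{b_i>N} b_i\lesssim\sum_{a(T)>N}\Big(1+\log\frac{a(T)}N\Big).
\end{gathered}
\end{equation}

For $k\in\theta_i^{-1}\ZZ$, let $\hat\rho_i(k)$ be the mean value of $\rho_i(\varphi)e^{-\sqrt{-1}k\varphi}$. Define
$$H_i(X)=\theta_i\sum_{|k|\le1}|k|\,|\hat\rho_i(k)|^2 .$$
A bound on $\rho_i'$ controls this sum only with $k^2$ in place of $|k|$. Invariance under $\SL$ gives more.

\begin{proposition}\label{prop:half}
We have $\EE\sum_iH_i\lesssim N\log N$.
\end{proposition}

\begin{proof}
Let $\cY$ be the space of pairs $(X,p)$, where $p$ is a rightward horizontal direction at a zero of $X$. It is a cover of $\cH_1(\mu)$ of degree $N$, and $\nu$ lifts to a measure of mass $N$ on it. The universal cover of $\SL$ acts on $\cY$ and preserves this measure.

Let $E_\pm=A\pm\sqrt{-1}B$ act by differentiation on $L^2(\cY)$. The operators $A$ and $B$ are skew-adjoint. Hence for every $C^1$ vector $v$,
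$$\|E_+v\|^2-\|E_-v\|^2=-2\sqrt{-1}\,\langle[A,B]v,v\rangle .$$
Here the commutator is taken in the Lie algebra, and the identity extends from smooth vectors by density. Up to sign, $[A,B]$ is twice the generator of rotations. So a $C^1$ vector $v$ of weight $k$ under rotations satisfies
\begin{equation}\label{eq:bargmann}
4|k|\,\|v\|^2\le\|E_+v\|^2+\|E_-v\|^2 .
\end{equation}

Let $f(X,p)$ be the value of $\rho_i$ in the direction $p$. By \eqref{eq:chain} and the bound $\sys\lesssim1$, we have $|f|\lesssim \log N+\sum_T\log a(T)$. Thus $f\in L^2(\cY)$. By \eqref{eq:radius}, $f$ is locally a minimum of finitely many functions $\log\big((x^2+y^2)/2x\big)$, where $(x,y)$ is the holonomy of a saddle connection. It is therefore locally Lipschitz along orbits. Differentiating shows that $|Af|\le3$ and $|Bf|\le 2+|y/x|$ almost everywhere, so $|E_\pm f|\lesssim b_i$.

On the part of $\cY$ where $p$ is based at a zero of cone angle $2\pi\theta$, rotation has period $2\pi\theta$. Along a rotation orbit, $f$ is the function $\rho_i$. The Fourier component $f_k$ of $f$ thus satisfies
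$$\|f_k\|^2=\EE\sum_i\theta_i|\hat\rho_i(k)|^2,$$
where $\hat\rho_i(k)=0$ for $k\notin\theta_i^{-1}\ZZ$. The operators $E_\pm$ shift weights by two, so $E_\pm f_k$ is a Fourier component of $E_\pm f$. It is bounded by a constant times $\sum_i\int b_i$, which is in $L^2$ by \eqref{eq:moments} and \eqref{eq:b}. Hence $f_k$ is a $C^1$ vector.

Summing \eqref{eq:bargmann} over $|k|\le1$ gives
$$\EE\sum_iH_i\ \lesssim\ \sum_\pm\ \EE\sum_i\theta_i\sum_{|k|\le3}|\hat F^\pm_i(k)|^2,$$
where $F_i^\pm$ is the restriction of $E_\pm f$ to the rotation orbit. We have $|F_i^\pm|\lesssim b_i$. Split $F_i^\pm$ according to whether $b_i\le N$ or $b_i>N$. Apply Parseval's identity to the first part. Bound each of the $O(\theta_i)$ coefficients of the second part by its mean absolute value. This gives
$$\theta_i\sum_{|k|\le3}|\hat F^\pm_i(k)|^2\ \lesssim\ \int_{b_i\le N}b_i^2+\Big(\int_{b_i>N}b_i\Big)^2 .$$
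By \eqref{eq:b} and Cauchy--Schwarz, the sum of these terms over $i$ is at most a constant times
$$\sum_T\min\{a(T),N\}+N\sum_{a(T)>N}\Big(1+\log\frac{a(T)}N\Big)^2 .$$
The proposition now follows from \eqref{eq:moments}.
\end{proof}

\subsection{Strata with few zeros}

For $\Lambda\ge1$, let $\cG_\Lambda$ be the set of surfaces in $\cH_1(\mu)$ that have a unique Delaunay triangulation and satisfy
$$\cA(X)\le\Lambda N\qquad\text{and}\qquad\sum_i|I_i|^2\le\Lambda N .$$

\begin{corollary}\label{cor:good}
The complement of $\cG_\Lambda$ has measure $\lesssim\log^2(\Lambda N)/\Lambda$.
\end{corollary}

\begin{proof}
We have $|I_i|\le2\sum_{k\ne0}|\hat\rho_i(k)|$. By Cauchy--Schwarz,
$$\Big(\sum_{0<|k|\le1}|\hat\rho_i(k)|\Big)^2\lesssim H_i\log N,\qquad
\Big(\sum_{|k|>1}|\hat\rho_i(k)|\Big)^2\lesssim\theta_i\sum_kk^2|\hat\rho_i(k)|^2\lesssim\int b_i^2 .$$
Hence $\sum_i|I_i|^2\lesssim\log N\sum_iH_i+\cA(X)$. Now use Proposition~\ref{prop:half}, Markov's inequality and \eqref{eq:A-tail}.
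\end{proof}

\begin{thm}\label{thm:few}
For all $\Lambda\ge1$,
$$\nu\Big\{\sys<N^{-1/2}\exp\big(-\sqrt{\Lambda nN}\big)\Big\}\ \lesssim\ \frac{\log^2(\Lambda N)}{\Lambda}.$$
\end{thm}

\begin{proof}
The intervals $I_i$ of adjacent Voronoi cells meet, so their union is an interval. Its left endpoint is $\log(\sys(X)/2)$. Since the area is one, its right endpoint is at least $-\frac12\log(\pi N)$. On $\cG_\Lambda$ its length is at most $\sum_i|I_i|\le\sqrt{\Lambda nN}$.
\end{proof}

If $n$ is comparable to $g$, this bound is still exponential. The next two sections deal with that case.

\section{Energy along a Teichm\"uller disk}
\label{sec:energy}

\subsection{The second variation}

Let $H^1(X)$ be the Sobolev space of real functions on the compact surface $X$, let $H^{-1}(X)$ be its dual, and put $Q(u,v)=\int_X\nabla u\cdot\nabla v$. For $\kappa>0$ and $\xi\in H^{-1}(X)$, the \emph{screened potential} $u=G_\kappa\xi$ is the solution of
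\begin{equation}\label{eq:weak}
Q(u,v)+\kappa\int_X uv=\xi(v)\qquad\text{for all }v\in H^1(X).
\end{equation}
Its \emph{energy} is
$$e_\kappa(\xi)=\xi(u)=\sup_v\big(2\xi(v)-Q(v,v)-\kappa\|v\|^2\big),$$
and $\partial_\kappa e_\kappa(\xi)=-\|G_\kappa\xi\|^2$. By elliptic regularity, $G_\kappa\colon L^2(X)\to C(X)$ is compact. By duality, $G_\kappa$ extends to finite measures and takes weakly convergent sequences to sequences that converge in $L^2$.

For a pair of functions $w=(w_1,w_2)$ in $H^1(X)$, put $\mathsf Dw=A\nabla w_1+B\nabla w_2$ in flat coordinates. Define
$$D_\kappa(X,\xi)=\inf_w\big(\|\nabla u-\mathsf Dw\|^2+\kappa\|w\|^2\big),\qquad u=G_\kappa\xi .$$

An element $h\in\SL$ gives an affine map $X\to hX$, which carries $\xi$ to $h_*\xi$. The energy of $h_*\xi$ on $hX$ is a smooth function on $\SO\backslash\SL$. We give this space the metric of curvature $-4$ and denote its Laplacian by $\Delta$.

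\begin{proposition}\label{prop:variation}
We have $\Delta\, e_\kappa(h_*\xi)=-8D_\kappa(hX,h_*\xi)$.
\end{proposition}

\begin{proof}
We may assume that $h$ is the identity. Then $\Delta$ is the sum of the second derivatives along $\exp(tY)$ for $Y=A$ and $Y=B$. Put $Q_Y(u,v)=\int Y\nabla u\cdot\nabla v$. Pulled back to $X$, the Dirichlet form of $\exp(tY)X$ is $\cosh(2t)\,Q-\sinh(2t)\,Q_Y$, and the area form is unchanged. Differentiating the inverse of the operator in \eqref{eq:weak} twice gives
$$\frac{d^2}{dt^2}\Big|_{t=0}e_\kappa=-4Q(u,u)+8\sup_{v}\big(2Q_Y(u,v)-Q(v,v)-\kappa\|v\|^2\big).$$
A direct computation gives
$$\|\mathsf Dw\|^2=Q(w_1,w_1)+Q(w_2,w_2)+2\int_X dw_1\wedge dw_2 .$$
The last integral vanishes because $X$ is closed. Adding the contributions of $A$ and $B$, we obtain
$$\Delta e_\kappa=-8\|\nabla u\|^2+8\sup_w\Big(2\int_X\nabla u\cdot\mathsf Dw-\|\mathsf Dw\|^2-\kappa\|w\|^2\Big)=-8D_\kappa .\qedhere$$
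\end{proof}

The quantity $D_\kappa$ is large whenever a large flux crosses a small flat region.

\begin{lemma}\label{lem:flux}
Let $\chi$ be a smooth function that is constant near each zero, and let $u=G_\kappa\xi$. Then
$$\Big(\xi(\chi)-\kappa\int_Xu\chi\Big)^2\lesssim D_\kappa(X,\xi)\,\big(\|\nabla\chi\|^2+\kappa^{-1}\|\nabla^2\chi\|^2\big).$$
\end{lemma}

\begin{proof}
By \eqref{eq:weak}, the left side is $Q(u,\chi)^2$. For any $w$, write $\nabla u=(\nabla u-\mathsf Dw)+\mathsf Dw$ and integrate the second term by parts. This gives $|Q(u,\chi)|\lesssim\|\nabla u-\mathsf Dw\|\,\|\nabla\chi\|+\|w\|\,\|\nabla^2\chi\|$. Apply Cauchy--Schwarz and take the infimum over $w$.
\end{proof}

\subsection{Charges at the zeros}

Let $Z=\sum_i\theta_i\delta_{\sigma_i}$. For $0<\varepsilon\le\sys(X)/4$, an \emph{$\varepsilon$-smoothing} of $Z$ is a positive measure in $H^{-1}(X)$ of total mass $N$ that gives mass $\theta_i$ to the closed disk of radius $\varepsilon$ about each $\sigma_i$. Let $Z_\varepsilon$ be the smoothing that is uniform on the circles of radius $\varepsilon$.

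\begin{lemma}\label{lem:self}
Let $0<\varepsilon<\varrho\le\sys(X)/4$.
\begin{itemize}
\item[(1)] We have $e_\kappa(Z_\varepsilon)\le e_\kappa(Z_\varrho)+\frac N{2\pi}\log\frac\varrho\varepsilon$.
\item[(2)] If $\kappa\varrho^2\le1$, every $\varepsilon$-smoothing $\xi$ satisfies $e_\kappa(\xi)\ge\frac N{2\pi}\log\frac\varrho\varepsilon-N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d$ be the distance to the set of zeros, and put
$$v=\tfrac1{2\pi}\min\{\log^+(\varrho/d),\ \log(\varrho/\varepsilon)\}.$$
In polar coordinates one finds
$$Q(v,\cdot)=Z_\varepsilon-Z_\varrho,\qquad Q(v,v)=\xi(v)=\frac N{2\pi}\log\frac\varrho\varepsilon,\qquad\|v\|^2\le N\varrho^2 .$$
Using $v$ as a test function proves (2).

For (1), the same formulas give $e_\kappa(Z_\varepsilon-Z_\varrho)\le Q(v,v)$. The function $u=G_\kappa Z_\varrho$ is nonnegative, hence subharmonic in the disks of radius $\varrho$. So $(Z_\varepsilon-Z_\varrho)(u)\le0$. The claim now follows from
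$$e_\kappa(Z_\varepsilon)=e_\kappa(Z_\varrho)+2(Z_\varepsilon-Z_\varrho)(u)+e_\kappa(Z_\varepsilon-Z_\varrho).\qedhere$$
\end{proof}

The total charge is $N$, and $D_\kappa$ is quadratic in the charge. The next proposition shows that its average is nevertheless of order at most $N$, for every value of $\kappa$.

\begin{proposition}\label{prop:average}
For every $X\in\cH_1(\mu)$ and $\kappa_1\ge1$ there is a number $c(X,\kappa_1)$ with the following property. If $\tau\ge2$ and $\varepsilon$ is small enough in terms of $X$, $\kappa_1$ and $\tau$, then for all $\kappa\in[1,\kappa_1]$,
$$\int_1^{\tau-1}\int_0^{2\pi}D_\kappa\big(g_tr_\psi X,\,(g_tr_\psi)_*Z_\varepsilon\big)\,\frac{d\psi}{2\pi}\,dt\ \le\ N\tau+c(X,\kappa_1).$$
\end{proposition}

\begin{proof}
Let $\bar D(t)$ be the inner integral, and let $F(t)$ be the mean of $e_\kappa((g_tr_\psi)_*Z_\varepsilon)$ over $\psi$. Proposition~\ref{prop:variation} gives $F''+2\coth(2t)F'=-8\bar D$. Therefore
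$$F(0)-F(\tau)=8\int_0^\tau\bar D(t)\int_t^\tau\frac{\sinh 2t}{\sinh 2t'}\,dt'\,dt\ \ge\ \int_1^{\tau-1}\bar D(t)\,dt ,$$
where we used $\sinh(2t)/\sinh(2t+2)>1/8$ for $t\ge1$.

Put $\varrho=\min\{\sys(X)/4,\ \kappa_1^{-1/2}\}$ and take $\varepsilon<\varrho e^{-2\tau}$. By Lemma~\ref{lem:self}(1),
$$F(0)\le e_1(Z_\varrho)+\frac N{2\pi}\log\frac\varrho\varepsilon .$$
The surface $g_\tau r_\psi X$ has systole at least $4\varrho e^{-\tau}$, and the image of $Z_\varepsilon$ on it is an $\varepsilon e^\tau$-smoothing. By Lemma~\ref{lem:self}(2),
$$F(\tau)\ge\frac N{2\pi}\Big(\log\frac\varrho\varepsilon-2\tau\Big)-N .$$
The terms involving $\varepsilon$ cancel in $F(0)-F(\tau)$, so we can take $c(X,\kappa_1)=e_1(Z_\varrho)+N$.
\end{proof}

\section{The measure of the thin part}
\label{sec:main}

\subsection{A bound for the potential}

To use Lemma~\ref{lem:flux}, we need to know that the screening does not absorb the flux before it reaches the region where we measure it. The following estimate ensures this for most $\kappa$.

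\begin{lemma}\label{lem:potential}
If $1\le\kappa_1\le\sys(X)^{-2}$, then $\displaystyle\int_1^{\kappa_1}\|G_\kappa Z\|^2\,d\kappa\lesssim N^2\cA(X)$.
\end{lemma}

\begin{proof}
Put $\varrho=\sys(X)/4$. By Lemma~\ref{lem:self},
$$\int_1^{\kappa_1}\|G_\kappa Z_\varepsilon\|^2\,d\kappa=e_1(Z_\varepsilon)-e_{\kappa_1}(Z_\varepsilon)\le e_1(Z_\varrho)+N .$$
By Fatou's lemma, it suffices to show that $e_1(Z_\varrho)\lesssim N^2\cA(X)$. This follows if, for every $v\in H^1(X)$, the mean $\bar v_i$ of $v$ on the circle of radius $\varrho$ about $\sigma_i$ satisfies
\begin{equation}\label{eq:resistance}
|\bar v_i|\lesssim\sqrt{\cA(X)}\,\big(\|\nabla v\|+\|v\|\big).
\end{equation}

Let $\gamma$ be a shortest saddle connection at $\sigma_i$. Let $v_\gamma$ be the mean of $v$, with respect to $dr/r$, on the part $\ell_i/4\le r\le\ell_i/2$ of $\gamma$. The disk of radius $\ell_i/2$ about $\sigma_i$ is embedded. Cauchy--Schwarz in the coordinates $(\log r,\varphi)$ gives
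$$|\bar v_i-v_\gamma|^2\lesssim\big(\theta_i+\log(\ell_i/\varrho)\big)\|\nabla v\|^2\lesssim\cA(X)\,\|\nabla v\|^2 .$$
The last step uses $\theta_i\le N\le\cA(X)$ and \eqref{eq:chain}.

Next let $T$ be a Delaunay triangle. An affine map from a fixed triangle onto $T$ distorts the Dirichlet integral by a factor
$$\lesssim\operatorname{diam}(T)^2/\Area(T)\le4a(T).$$
Consider a mean of $v$ on a side of $T$, taken with a bounded density relative to normalized length. By the trace and Poincar\'e inequalities on the fixed triangle, it differs from the mean of $v$ on $T$ by $\lesssim\sqrt{a(T)}\,\|\nabla v\|_{L^2(T)}$.

Join a triangle adjacent to the edge $\gamma$ to a triangle $T_0$ of area at least $1/2N$, by a chain of distinct adjacent triangles. Summing along the chain and using Cauchy--Schwarz, we see that $v_\gamma$ differs from the mean of $v$ on $T_0$ by $\lesssim\sqrt{\cA(X)}\,\|\nabla v\|$. The mean on $T_0$ has absolute value at most $\sqrt{2N}\,\|v\|$. This proves \eqref{eq:resistance}.
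\end{proof}

\subsection{Very thin surfaces have large flux}

From now on $N$ is larger than a suitable absolute constant. We set
$$K=N^{9/10},\qquad\Lambda=N^{1/100},\qquad W=\frac{\Lambda N}K=N^{11/100},\qquad\cB=\cG_\Lambda\cap\{\sys\le e^{-K}\}.$$
For $s\in[K/4,K/2]$ put $\kappa(s)=c_0W^{-5}e^{2s}$, where $c_0\in(0,1)$ is a small absolute constant chosen below. For large $N$ we have $1\le\kappa(s)\le e^K$.

\begin{proposition}\label{prop:lower}
Let $X\in\cB$, and let $\xi_j$ be $\varepsilon_j$-smoothings of $Z$ with $\varepsilon_j\to0$. Then
$$\liminf_{j\to\infty}\int_{K/4}^{K/2}D_{\kappa(s)}(X,\xi_j)\,ds\ \gtrsim\ KN^2W^{-9}.$$
\end{proposition}

\begin{proof}
Write $r=e^{-s}$ and $\kappa=\kappa(s)$. Let $S_r$ be the set of zeros $\sigma_i$ with $\ell_i\le8r$, and let $q(r)$ be the sum of $\theta_i$ over $S_r$.

\emph{Step 1: $S_r$ carries a large charge.} Every interval $J_T$ has length at most $\log(\Lambda N)\le2\log N$. By \eqref{eq:chain}, these intervals cover $[-K,-3K/4]$. So at least $K/(8\log N)$ of them meet it. The corresponding triangles have $2R_T\le e^{-K/2}\le r$, so all their vertices belong to $S_r$. Adding up their angles gives
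\begin{equation}\label{eq:charge}
q(r)\ \ge\ \frac K{16\log N}\ \ge\ \frac K\Lambda=\frac NW .
\end{equation}

\emph{Step 2: the neighborhood of $S_r$ is usually small.} Put $V_r=\{x:\dist(x,S_r)\le3r\}$ and $\alpha(r)=\Area(V_r)/r^2$. A zero outside $S_r$ has distance greater than $8r$ from every other zero. So $V_r$ lies in the closed Voronoi cells of the zeros in $S_r$, and
$$\sqrt{\alpha(r)}\ \lesssim\ \sum_{\sigma_i\in S_r}\sqrt{\theta_i}\,\min\Big\{1,\ \frac{\max R_i}r\Big\}.$$
The zero $\sigma_i$ belongs to $S_r$ exactly when $r\ge\frac14\min R_i$. Hence
$$\int_{K/4}^{K/2}\sqrt{\alpha(r)}\,ds\ \lesssim\ \sum_i\sqrt{\theta_i}\,\big(|I_i|+1\big)\ \lesssim\ \Lambda N ,$$
by Cauchy--Schwarz and the definition of $\cG_\Lambda$. Put $u_\kappa=G_\kappa Z$. Lemma~\ref{lem:potential} with $\kappa_1=e^K$ gives
$$\int_{K/4}^{K/2}\kappa\|u_\kappa\|^2\,ds\ \lesssim\ \Lambda N^3 .$$
By Markov's inequality, there is a set of $s\in[K/4,K/2]$ of measure at least $K/8$ on which
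\begin{equation}\label{eq:good-scale}
\alpha(r)\lesssim W^2\qquad\text{and}\qquad\kappa\|u_\kappa\|^2\lesssim N^2W .
\end{equation}
The implicit constants do not depend on $c_0$. Fix such an $s$.

\emph{Step 3: the flux out of $V_r$.} At points with $r\le\dist(x,S_r)\le3r$, the flat disk of radius $r/2$ is immersed and contains no zero. There we can convolve the indicator function of $\{\dist(\cdot,S_r)\le2r\}$ with a standard mollifier of radius $r/2$. Extend the result by $1$ on the inside and by $0$ on the outside. We obtain a smooth function $\chi$ with values in $[0,1]$, supported in $V_r$. It equals $1$ near $S_r$ and $0$ near the other zeros. It satisfies $|\nabla\chi|\lesssim r^{-1}$ and $|\nabla^2\chi|\lesssim r^{-2}$. Since $\kappa r^2=c_0W^{-5}$, the bounds \eqref{eq:good-scale} give
$$\|\nabla\chi\|^2+\kappa^{-1}\|\nabla^2\chi\|^2\ \lesssim\ \frac{\alpha(r)}{\kappa r^2}\ \lesssim\ \frac{W^7}{c_0}$$
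and
$$\kappa\Big|\int_Xu_\kappa\chi\Big|\ \le\ \big(\kappa\|u_\kappa\|^2\big)^{1/2}\big(\kappa r^2\alpha(r)\big)^{1/2}\ \lesssim\ \sqrt{c_0}\,\frac NW .$$
Choose $c_0$ so that the left side of the last inequality is at most $N/2W$.

For large $j$ we have $\xi_j(\chi)=q(r)$, and $G_\kappa\xi_j\to u_\kappa$ in $L^2$. Lemma~\ref{lem:flux} and \eqref{eq:charge} now give
$$\liminf_{j\to\infty}D_\kappa(X,\xi_j)\ \gtrsim\ (N/W)^2\,W^{-7}=N^2W^{-9}.$$
Integrating over $s$ and applying Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of the main result}

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every $\mu$ and every $\SL$-invariant probability measure $\nu$ on $\cH_1(\mu)$,
$$\nu\{\sys\le\exp(-N^{9/10})\}\le CN^{-1/200}.$$
\end{thm}

\begin{proof}
We may assume that $N$ is large. Fix $X\in\cH_1(\mu)$ and $\tau\ge2$. Apply Proposition~\ref{prop:average} with $\kappa_1=e^K$ and $\kappa=\kappa(s)$, and integrate over $s\in[K/4,K/2]$. Then let $\varepsilon\to0$ along a sequence. Proposition~\ref{prop:lower} applies to every $(t,\psi)$ with $g_tr_\psi X\in\cB$. By Fatou's lemma,
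$$N^2W^{-9}\int_1^{\tau-1}\int_0^{2\pi}\mathbf 1_\cB(g_tr_\psi X)\,\frac{d\psi}{2\pi}\,dt\ \lesssim\ N\tau+c(X,e^K).$$
Consequently every $X$ satisfies
$$\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\int_0^{2\pi}\mathbf 1_\cB(g_tr_\psi X)\,\frac{d\psi}{2\pi}\,dt\ \lesssim\ \frac{W^9}N=N^{-1/100}.$$
These averages are bounded by $1$, and by invariance each has expectation $\nu(\cB)$. The reverse Fatou lemma gives $\nu(\cB)\lesssim N^{-1/100}$. By Corollary~\ref{cor:good}, the complement of $\cG_\Lambda$ has measure $\lesssim N^{-1/100}\log^2N$. Adding the two bounds proves the theorem.
\end{proof}

\begin{corollary}\label{cor:every}
There is an absolute constant $C$ such that every $X\in\cH_1(\mu)$ has the following properties.
\begin{itemize}
\item[(1)] For almost every $\psi$, the set of $t\ge0$ with $\sys(g_tr_\psi X)>\exp(-N^{9/10})$ has lower density at least $1-CN^{-1/200}$.
\item[(2)] There is $h\in\SL$ with $\sys(hX)\ge\exp(-Cg^{9/10})$.
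\end{itemize}
\end{corollary}

\begin{proof}
By Eskin--Mirzakhani--Mohammadi (\cite{EMM}), the closure of $\SL\cdot X$ is the support of an affine invariant probability measure $\nu$. By Chaika--Eskin (\cite{CE}), for almost every $\psi$ the time averages of compactly supported continuous functions along $g_tr_\psi X$ converge to their $\nu$-integrals. Such a ray therefore visits each open set $U$ with lower density at least $\nu(U)$. So (1) follows from Theorem~\ref{thm:main}.

For large $N$, (2) follows from (1). For bounded $N$, apply the same argument to Theorem~\ref{thm:few}, with $\Lambda$ a large constant.
\end{proof}

\begin{remark}
We have not optimized the exponents. The main loss is in Step 3 above, where we give up a power of $W$ to keep the flux from being absorbed below the scale $r$. Here $W$ is roughly the number of triangles per scale. Any loss of a fixed power of $W$ leads to a stretched exponential bound, so a polynomial bound would need a new idea at this point.
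\end{remark}

\end{document}
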